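\documentclass[12pt]{amsart}
\usepackage[a4paper,margin=2.8cm]{geometry}
\usepackage{amssymb,enumerate}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemm}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[theorem]{Definition}
\newtheorem{exmp}[theorem]{Example}
\theoremstyle{remark}
\newtheorem{rmrk}[theorem]{Remark}

\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\GL}{GL}
\newcommand\R{\mathbb{R}}
\newcommand\F{\mathbb{F}}
\newcommand\Sym{\mathfrak{S}}
\newcommand\eps{\varepsilon}

\begin{document}

\title[The covering number of the cube]{The simplicial covering number of the cube and of powers of polytopes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The covering number of a polytope is the least number of simplices, spanned by its vertices, whose union is the polytope.
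We prove that the covering number of the $n$-cube is $(\pi/e+o(1))^n n^{n/2}$.
The lower bound applies to all triangulations and dissections of the cube, with or without additional vertices, and improves the bounds of Smith and Glazyrin by an exponential factor.

More generally, we determine the covering number of the powers of any fixed polytope up to a subexponential factor.
The main step is a construction of matrices that nearly attain Hadamard's determinant bound and whose entries follow a prescribed distribution.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Simplicial Covers of the Cube}
We study the following two quantities.

\begin{defn}
Let $Q$ be a polytope of dimension $n$.
A \emph{vertex simplex} of $Q$ is an $n$-simplex whose vertices are vertices of $Q$.
The \emph{covering number} $C(Q)$ is the least number of vertex simplices with union $Q$.
We write $C^*(Q)$ for the least number of arbitrary $n$-simplices with union $Q$, so that $C^*(Q)\le C(Q)$.
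\end{defn}

How many simplices are needed for the cube $I^n=[0,1]^n$ has been studied since the 1970s, when the question arose in fixed point algorithms~\cite{Tod76}.
It is asked for triangulations, for dissections and for covers, and $C^*(I^n)$ is a lower bound in every version.
Minimal triangulations are known for $n\le 7$, see Hughes and Anderson~\cite{HA96}.
Bliss and Su studied the covering number and bounded it in small dimensions~\cite{BS05}.

For large $n$, Hadamard's inequality gives the lower bound $2^n n!/(n+1)^{(n+1)/2}$.
Smith gained an exponential factor by using hyperbolic volume~\cite{Smi00}.
Glazyrin proved that a dissection without additional vertices has at least $(n+1)^{(n-1)/2}$ simplices~\cite{Gla12}.
Table~\ref{tab:bounds} compares these results.
The best upper bound for $C(I^n)$ that we know in the literature is $O(0.816^n n!)$.
It comes from the triangulations of Orden and Santos~\cite{OS03}, who refined a construction of Haiman~\cite{Hai91}.

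Our first result determines the covering number up to a subexponential factor.

\begin{theorem}\label{thm:cube}
As $n\to\infty$, both $C(I^n)$ and $C^*(I^n)$ are
\[
\Big(\frac{\pi}{e}+o(1)\Big)^n n^{n/2}.
\]
In particular, every triangulation or dissection of $I^n$, with or without additional vertices, has at least $(\pi/e-o(1))^n n^{n/2}$ simplices.
\end{theorem}

\begin{table}[h]
\[\def\arraystretch{1.3}
\begin{array}{l|c|c}
 & c & \text{additional vertices allowed}\\ \hline\hline
\text{Hadamard's inequality} & 2/e\approx 0.74 & \text{yes}\\
\text{Smith} & \approx 0.93 & \text{yes}\\
\text{Glazyrin} & 1 & \text{no}\\ \hline
\text{Theorem~\ref{thm:cube}} & \pi/e\approx 1.16 & \text{yes}
\end{array}
\]
\caption{Lower bounds $(c-o(1))^n n^{n/2}$ for dissections of $I^n$.}
\label{tab:bounds}
\end{table}

\begin{rmrk}
The simplices in our covers overlap, and we do not claim that $\pi/e$ is also the right constant for triangulations.
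The theorem shows that a larger constant cannot come from any argument that applies to covers, such as Smith's argument with a different measure.
\end{rmrk}

\subsection{Powers of a Polytope}

The number $\pi$ in Theorem~\ref{thm:cube} is the value of an affine invariant on a segment.

\begin{defn}
Let $P\subset\R^d$ be a polytope of dimension $d\ge1$.
For $x\in P$ let $D_P(x)$ be the maximum of $\det\Cov(\mu)$ over all probability measures $\mu$ on the vertices of $P$ with mean $x$, where $\Cov$ is the covariance matrix.
We set
\[
\kappa(P):=\int_P D_P(x)^{-1/2}\,dx .
\]
\end{defn}

\begin{theorem}\label{thm:powers}
Fix a polytope $P$ of dimension $d\ge 1$ and put $n=dm$.
As $m\to\infty$, both $C(P^m)$ and $C^*(P^m)$ are
\[
\big(\kappa(P)+o(1)\big)^m\Big(\frac{\sqrt n}{e}\Big)^{n}.
\]
\end{theorem}

\begin{exmp}
For $P=[0,1]$ we have $D_P(x)=x(1-x)$ and $\kappa(P)=\pi$, so Theorem~\ref{thm:cube} is a special case of Theorem~\ref{thm:powers}.
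By Lemma~\ref{lem:basic} below, a product of $a$ segments and $b$ triangles has $\kappa=\pi^a(2\pi)^b$.
Seacrest and Su bounded the covering numbers of these products by linear programming~\cite{SS18}.
Theorem~\ref{thm:powers} gives their growth for every fixed ratio of $a$ to $b$.
\end{exmp}

To cover the cube efficiently near a point $x$, we need almost orthogonal matrices obtained by centering and scaling $0/1$-columns of densities $x_1,\dots,x_n$.
Hadamard matrices serve at the center of the cube, and symmetric designs serve for certain other constant densities, cf.~\cite{Rys56}.
Our last result supplies such matrices everywhere.

We call a probability measure on a Euclidean space of positive dimension \emph{isotropic} if it has finite support, mean zero and identity covariance.
Let $\nu=\nu_1\times\dots\times\nu_m$ be a product of isotropic measures.
A \emph{$\nu$-matrix} is a matrix whose rows lie in the support of $\nu$.
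Its columns fall into $m$ \emph{blocks}, one for each factor.
It is \emph{$\eps$-balanced} if, for every $j$, the empirical distribution of the rows of block $j$ has total variation distance at most $\eps$ from $\nu_j$.

\begin{theorem}\label{thm:det}
Fix isotropic measures $\mu_1,\dots,\mu_p$ and $\eps>0$, and let $q$ be sufficiently large.
For every product measure $\nu$ on $\R^q$ whose factors belong to $\{\mu_1,\dots,\mu_p\}$ there is an $\eps$-balanced $q\times q$ $\nu$-matrix $A$ with
\[
|\det A|\ge e^{-\eps q}q^{q/2}.
\]
\end{theorem}

By Hadamard's inequality, no such matrix has a determinant larger than $e^{O(\eps)q}q^{q/2}$.

Our constructions resemble two ideas from K\"uhne's work on the resonance arrangement~\cite{Kue20}.
To compute Betti numbers, he describes a tuple of $0/1$-vectors by a bounded \emph{prototype} and a partition of the coordinates, so that the linear relations depend on the prototype alone.
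We obtain Theorem~\ref{thm:det} by spreading one bounded prototype over many partitions of the rows.
To prove universality, he expresses arbitrary integer vectors through auxiliary $0/1$-vectors, which are then contracted.
Our proof has a similar, convex step: a few auxiliary vertices produce an almost arbitrary translation of a simplex, and Carath\'eodory's theorem removes them again.

Section~\ref{sec:cov} collects the properties of $\kappa$, and Section~\ref{sec:lower} proves the lower bound in Theorem~\ref{thm:powers}.
We construct the prototype and its copies in Section~\ref{sec:proto} and deduce Theorem~\ref{thm:det} in Section~\ref{sec:det}.
The upper bound in Theorem~\ref{thm:powers} occupies Sections~\ref{sec:translates} and~\ref{sec:upper}.

\section{Polytopes and their Covariances}\label{sec:cov}

We write $|\cdot|$ for the Euclidean norm of a vector and $\|\cdot\|$ for the Frobenius norm of a matrix.
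Volumes and covariances on a polytope are taken in its affine hull.
We use \emph{Fischer's inequality}: the determinant of a positive semidefinite block matrix is at most the product of the determinants of its diagonal blocks.

Let $\sigma\subset\R^n$ be a simplex with vertices $v_0,\dots,v_n$, and let $\mu$ give mass $\lambda_i$ to $v_i$.
If $H$ is the matrix with rows $(1,v_i)$, then $\Cov(\mu)$ is the Schur complement of the corner entry $1$ in $H^\top\operatorname{diag}(\lambda)H$.
Hence
\begin{equation}\label{eq:cov}
\det\Cov(\mu)=(n!\vol\sigma)^2\,\lambda_0\cdots\lambda_n .
\end{equation}

\begin{lemm}\label{lem:basic}
Let $P$ and $P'$ be polytopes of positive dimension, and let $d=\dim P$.
\begin{enumerate}[(i)]
\item Every finitely supported probability measure $\mu$ on $P$ with mean $x$ satisfies $\det\Cov(\mu)\le D_P(x)$.
\item $D_P$ is bounded, and it is positive and continuous on the interior of $P$.
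\item $\kappa(P)$ is finite. For a simplex it equals $\pi^{(d+1)/2}/\Gamma(\frac{d+1}2)$.
\item $\kappa(P\times P')=\kappa(P)\kappa(P')$.
\end{enumerate}
\end{lemm}

\begin{proof}
Replace each atom of $\mu$ by a measure on the vertices with the same mass and mean.
This adds a positive semidefinite matrix to the covariance, which proves (i).

The covariance of a mixture dominates the corresponding average of the covariances, and $\det^{1/d}$ is monotone and concave on positive semidefinite matrices.
So $D_P^{1/d}$ is concave, and therefore continuous on the interior.
It is positive there because an interior point is the mean of a measure that charges every vertex.
Boundedness is clear, so (ii) holds.

For a simplex, \eqref{eq:cov} turns $\kappa$ into the Dirichlet integral of $(\lambda_0\cdots\lambda_d)^{-1/2}$, which has the stated value.
In general, triangulate $P$ by vertex simplices $S$ and use $D_P\ge D_S$ on $S$.
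This proves (iii).

Fischer's inequality gives $D_{P\times P'}(x,x')\le D_P(x)D_{P'}(x')$, and product measures give equality.
This proves (iv).
\end{proof}

\section{The Lower Bound}\label{sec:lower}

Like Smith~\cite{Smi00}, we bound the mass of a simplex for a suitable measure.
The next lemma extends the form of Hadamard's inequality used by Glazyrin~\cite{Gla12}, which takes the column sums into account, from a simplex to its convex subsets.
In this section $n=dm$ and $N=n+1$, and points of $P^m$ are written $y=(y_1,\dots,y_m)$ with $y_j\in P$.

\begin{lemm}\label{lem:piece}
Let $\sigma\subseteq P^m$ be an $n$-simplex and let $K\subseteq\sigma$ be non-empty, compact and convex.
Then some $y\in K$ satisfies
\[
\vol K\le Ne^N N^{-N/2}\prod_{j=1}^m D_P(y_j)^{1/2}.
\]
\end{lemm}

\begin{proof}
We may assume $\vol K>0$.
Let $K'\subset\R^N$ be the set of barycentric coordinate vectors of the points of $K$.
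Choose $p\in K'$ with $p_0\cdots p_n$ maximal, and let $y\in K$ be the corresponding point.
All $p_i$ are positive.
Differentiating $\sum_i\log p_i$ in the direction of any $\lambda\in K'$ gives $\sum_i\lambda_i/p_i\le N$.

The pyramid with base $K'$ and apex $0$ therefore lies in $\{\lambda\ge0\mid\sum_i\lambda_i/p_i\le N\}$.
This set has volume $N^N\prod_ip_i/N!\le e^N\prod_i p_i$, while the pyramid has volume $\vol K/(N\,n!\vol\sigma)$.
Since $\prod_ip_i\le N^{-N}$, we get
\[
\vol K\le Ne^N\,n!\vol\sigma\prod_i p_i\le Ne^NN^{-N/2}\cdot n!\vol\sigma\prod_ip_i^{1/2}.
\]
Let $\mu$ be the measure with masses $p_i$ on the vertices of $\sigma$.
Its $j$-th marginal is a measure on $P$ with mean $y_j$.
By \eqref{eq:cov}, Fischer's inequality and Lemma~\ref{lem:basic}~(i),
\[
(n!\vol\sigma)^2\prod_ip_i=\det\Cov(\mu)\le\prod_jD_P(y_j).\qedhere
\]
\end{proof}

We now cover a simplex by few convex pieces on which a product density is almost constant.
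The pieces come from Maurey's sampling argument~\cite{Pis81}, and the scheme resembles the mean field bounds of Chatterjee and Dembo~\cite{CD16}.

\begin{proof}[Proof of the lower bound in Theorem~\ref{thm:powers}]
Scale $P$ to diameter $1$ and let $\eps>0$.
The functions
\[
f_k(x):=\inf_{y\in P}\big(D_P(y)^{-1/2}+k|x-y|\big)
\]
are Lipschitz, bounded away from zero and at most $D_P^{-1/2}$.
On the interior of $P$ they increase to $D_P^{-1/2}$.
Fix $f=f_k$ with $\int_Pf\ge\kappa(P)-\eps$, let $L$ be a Lipschitz constant of $\log f$, and put $F(x):=\prod_jf(x_j)$.

Let $\sigma\subseteq P^m$ be an $n$-simplex and let $s=\lceil\sqrt m\rceil$.
Given $x\in\sigma$, sample $s$ vertices of $\sigma$ independently according to the barycentric coordinates of $x$.
Their average has expected squared distance at most $m/s$ from $x$.
So $\sigma$ is covered by at most $N^s$ sets $K$, each the intersection of $\sigma$ with a ball of radius $\sqrt{m/s}$.

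If $x,y$ lie in the same set $K$, then $\sum_j|x_j-y_j|\le 2m/\sqrt s$ by Cauchy--Schwarz, and thus $F(x)\le e^{2Lm/\sqrt s}F(y)$.
We take $y$ from Lemma~\ref{lem:piece}, use $F(y)\prod_jD_P(y_j)^{1/2}\le1$, and sum over the sets $K$:
\[
\int_\sigma F\le N^{s+1}e^{2Lm/\sqrt s}\,e^NN^{-N/2}=e^{o(m)}\Big(\frac e{\sqrt n}\Big)^n .
\]
This estimate is uniform in $\sigma$.
As $\int_{P^m}F=(\int_Pf)^m$ and $\eps$ is arbitrary, it follows that $C^*(P^m)\ge(\kappa(P)-o(1))^m(\sqrt n/e)^n$.
\end{proof}

\section{Prototypes and Flat Matrices}\label{sec:proto}

We first control most singular values, and turn to the determinant in the next section.

\begin{defn}
An $N\times q$ $\nu$-matrix is \emph{$\eps$-flat} if it is $\eps$-balanced and at least $(1-\eps)\max(N,q)$ of its singular values are at least $(1-\eps)\sqrt N$.
\end{defn}

We assemble flat matrices from pieces that occupy different parts of Fourier space, as is done for difference sets by McFarland~\cite{McF73} and by Davis and Jedwab~\cite{DJ97}.
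The pieces are packed with Pippenger's version of the Frankl--R\"odl theorem.

\begin{theorem}[\cite{FR85,PS89}]\label{thm:nibble}
For all $r\ge2$ and $\alpha>0$ there is $\gamma>0$ with the following property.
Suppose that, for some $\Delta>0$, all degrees of an $r$-uniform hypergraph lie between $(1-\gamma)\Delta$ and $(1+\gamma)\Delta$, and any two vertices lie in at most $\gamma\Delta$ common edges.
Then some matching covers all but a fraction $\alpha$ of the vertices.
\end{theorem}

The symmetric group $\Sym_M$ acts on $M\times d$ matrices by permuting the rows.
Let $V=\F_2^k$ and $K=2^k$.
A \emph{prototype} is a family $(\xi_z)_{z\in V}$ of $M\times d$ matrices.
Its Fourier coefficients are
\[
\widehat\xi_a:=K^{-1/2}\sum_{z\in V}(-1)^{a\cdot z}\xi_z\qquad(a\in V).
\]
Whatever the distribution of its rows, the Fourier coefficients of a random prototype look Gaussian.
The same holds for the blocks of a random orthogonal matrix, so the two nearly agree up to the order of the rows.

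\begin{lemm}\label{lem:proto}
Let $\mu$ be isotropic on $\R^d$ and let $0<\alpha<1/100$.
There is $k$ with $K>1+1/\alpha$ such that the following holds for all sufficiently large $J$ and $M=dJ$.
There exist a prototype $(\xi_z)_{z\in V}$, matrices $U,O_1,\dots,O_{J'}$ of size $M\times d$ with $J'\ge(1-\alpha)J$, permutations $\tau_a\in\Sym_M$ for $a\in V\setminus\{0\}$, and distinct permutations $\pi_1,\dots,\pi_{J'}\in\Sym_M$ such that
\begin{enumerate}
\item[$(P1)$] each $\xi_z$ is an $\alpha$-balanced $\mu$-matrix,
\item[$(P2)$] the $dJ'$ columns of $O_1,\dots,O_{J'}$ are orthogonal and have length $\sqrt M$,
\item[$(P3)$] $\|\widehat\xi_a-\tau_aU\|\le2\alpha\sqrt M$ for all $a\ne0$, and $\|O_j-\pi_jU\|\le2\alpha\sqrt M$ for all $j$.
\end{enumerate}
\end{lemm}

\begin{proof}
Let $W_2$ be the quadratic Wasserstein distance.
Convergence in $W_2$ is equivalent to weak convergence together with convergence of second moments~\cite[Theorem 6.9]{Vil09}.
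Call an $M\times d$ matrix \emph{good} if the empirical distribution of its rows has $W_2$-distance less than $\alpha$ from the standard Gaussian measure.
By Birkhoff's theorem, two empirical measures on $M$ points have an optimal coupling given by a permutation.
So any two good matrices differ by at most $2\alpha\sqrt M$ after a permutation of the rows.

Draw all rows of all $\xi_z$ independently from $\mu$.
For $a\ne0$ the rows of $\widehat\xi_a$ are independent.
Each is distributed as $K^{-1/2}$ times a sum of $K/2$ independent copies of $Y-Y'$, where $Y,Y'$ are independent with law $\mu$.
This distribution has identity covariance.
By the central limit theorem we can fix a large $k$ for which its $W_2$-distance from the Gaussian is less than $\alpha/2$.
By the law of large numbers, with probability tending to $1$ as $J\to\infty$, property $(P1)$ holds and all $\widehat\xi_a$ with $a\ne0$ are good.

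Next, multiply a Haar distributed orthogonal $M\times M$ matrix by $\sqrt M$ and split it into $J$ blocks of $d$ columns.
Each block is distributed as $Z(Z^\top Z/M)^{-1/2}$, where $Z$ is an $M\times d$ standard Gaussian matrix.
Since $Z^\top Z/M$ tends to the identity, each block is good with probability tending to $1$.
For large $J$, some outcome therefore has $J'\ge(1-\alpha)J$ good blocks $O_1,\dots,O_{J'}$.
With $U:=O_1$ we obtain $(P2)$ and $(P3)$.
The $\pi_j$ are distinct because $\|O_i-O_j\|=\sqrt{2dM}>4\alpha\sqrt M$ for $i\neq j$.
\end{proof}

\begin{prop}\label{prop:flat}
Let $\mu$ be isotropic on $\R^d$ and let $\eps>0$.
For every sufficiently large $\ell$ there are $\ell'\ge\ell$ and an $\eps$-flat $\mu^{\ell'}$-matrix whose numbers of rows and of columns both lie between $d\ell$ and $(1+\eps)d\ell$.
\end{prop}

\begin{proof}
Choose $0<\alpha<\min(1/100,\eps/20,\eps^2)$ and take the data of Lemma~\ref{lem:proto} for some large $J$.
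Let $\Lambda=\F_2^h$ and $N=2^hM$, where $h\to\infty$ while all other data are fixed.
We regard an $N\times d$ block as a stack of $M\times d$ \emph{slices} indexed by $u\in\Lambda$.

\begin{description}
\item[Step 1: Copies of the prototype]
Let $L:V\to\Lambda$ be linear and injective, and let $g\in\Sym_M$.
The \emph{copy} of the prototype given by $(L,g)$ consists of $K$ blocks indexed by $z\in V$, where block $z$ has the slices $g\,\xi_{L^\top u+z}$.
Each block is $\alpha$-balanced by $(P1)$.
The Fourier transform in $z$ is an orthogonal transformation of the $dK$ columns of the copy.
It produces blocks indexed by $a\in V$ with slices
\begin{equation}\label{eq:fourier}
K^{-1/2}\sum_{z\in V}(-1)^{a\cdot z}g\,\xi_{L^\top u+z}=(-1)^{La\cdot u}\,g\,\widehat\xi_a .
\end{equation}

\item[Step 2: Choosing the copies]
Let $\mathcal H$ be the $(K-1)$-uniform hypergraph on $(\Lambda\setminus\{0\})\times\Sym_M$ whose edges are the distinct sets of the form
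\[
\{(La,g\tau_a)\mid a\in V\setminus\{0\}\}
\]
with $(L,g)$ as in Step 1.
The vertices of an edge have distinct first coordinates.
The group $\GL(\Lambda)\times\Sym_M$ preserves $\mathcal H$ and is transitive on its vertices, so $\mathcal H$ is regular of some degree $\Delta$.

Fix a vertex $v=(\chi,g)$.
The stabilizer of $\chi$ in $\GL(\Lambda)$ is transitive on $\Lambda\setminus\{0,\chi\}$.
Hence, for each $\chi'\notin\{0,\chi\}$, the number of edges through $v$ that have a vertex with first coordinate $\chi'$ is at most
\begin{equation}\label{eq:codeg}
K\Delta/(2^h-2).
\end{equation}
This also bounds all codegrees.

Choose independent uniform permutations $g_\chi\in\Sym_M$ for $\chi\ne0$, and \emph{keep} the vertices $(\chi,g_\chi\pi_j)$ with $1\le j\le J'$.
Each vertex is kept with probability $\theta=J'/M!$, which does not depend on $h$.
Let $Z_v$ count the edges through $v$ whose other vertices are all kept.
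Its expectation is $\theta^{K-2}\Delta$.
It does not depend on $g_\chi$, and changing any other $g_{\chi'}$ changes it by at most \eqref{eq:codeg}.
The bounded differences inequality~\cite{McD89} gives
\[
\Pr\big(|Z_v-\theta^{K-2}\Delta|>\Delta/h\big)\le2\exp\Big(-\frac{2(2^h-2)}{K^2h^2}\Big).
\]
There are fewer than $2^hM!$ vertices.
So we can fix the $g_\chi$ such that the hypergraph induced on the kept vertices has all degrees $(1+o(1))\theta^{K-2}\Delta$ and all codegrees $o(\Delta)$.
For large $h$, Theorem~\ref{thm:nibble} yields a matching that covers all but a fraction $\alpha$ of the $(2^h-1)J'$ kept vertices.

Choose one pair $(L,g)$ for each edge of the matching, and let $A$ consist of the corresponding copies, side by side.
Let $r$ be $d$ times the number of covered vertices.
Then $(1-3\alpha)N\le r\le N$, and $A$ has $rK/(K-1)\le(1+\alpha)N$ columns.

\item[Step 3: Singular values]
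Apply \eqref{eq:fourier} to every copy and discard the blocks with $a=0$.
This gives an $N\times r$ matrix $\widehat A$ with one block for each covered vertex $(La,g\tau_a)=(\chi,g_\chi\pi_j)$.
Since $g\tau_aU=g_\chi\pi_jU$, property $(P3)$ implies
\[
\|g\,\widehat\xi_a-g_\chi O_j\|\le4\alpha\sqrt M .
\]
Let $B$ arise from $\widehat A$ by replacing each such block by the block with slices $(-1)^{\chi\cdot u}g_\chi O_j$.
Each pair $(\chi,j)$ occurs at most once.
By $(P2)$ and the orthogonality of characters, the columns of $B$ are orthogonal of length $\sqrt N$.

Moreover, $\|\widehat A-B\|^2\le16\alpha^2N^2$.
So at most $16\alpha N$ singular values of $\widehat A-B$ exceed $\sqrt{\alpha N}$.
It follows that $|\widehat Ax|\ge(1-\sqrt\alpha)\sqrt N|x|$ on a subspace of dimension at least $r-16\alpha N\ge(1-19\alpha)N$.
The matrix $\widehat A$ arose from $A$ by an orthogonal transformation and the deletion of columns.
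Hence $A$ has at least $(1-19\alpha)N$ singular values of size at least $(1-\sqrt\alpha)\sqrt N$, and $A$ is $\eps$-flat.

\item[Step 4: The size]
Fix a sufficiently large integer $J_0\ge1/\alpha$.
The construction works for all $J_0\le J\le2J_0$ and all large $h$.
Consecutive values of $N=2^hdJ$ then have ratio at most $1+\alpha$.
For large $\ell$ we may thus take $(1+4\alpha)d\ell\le N\le(1+6\alpha)d\ell$.
The number of columns then lies between $d\ell$ and $(1+8\alpha)d\ell$.\qedhere
\end{description}
\end{proof}

\section{Proof of Theorem~\ref{thm:det}}\label{sec:det}

It remains to adjust the number of blocks of each kind and to remove the small singular values.

\begin{proof}[Proof of Theorem~\ref{thm:det}]
Let $\alpha>0$ be small.
Implied constants depend only on $\mu_1,\dots,\mu_p$.
Suppose that $\mu_i$ occurs $k_i$ times in $\nu$, and put
\[
\ell:=\lceil\alpha q\rceil,\qquad \mu:=\prod_{i=1}^p\mu_i^{\lceil k_i/\ell\rceil}.
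\]
The exponents are at most $1+1/\alpha$, so for fixed $\alpha$ only finitely many measures $\mu$ arise.
If $\mu$ lives on $\R^d$, then $q\le d\ell\le(1+O(\alpha))q$ for large $q$.

Proposition~\ref{prop:flat} gives an $\alpha$-flat $\mu^{\ell'}$-matrix.
It stays $\alpha$-balanced when we split each block into blocks for the $\mu_i$, because taking marginals does not increase total variation distance.
After deleting $O(\alpha q)$ rows and blocks and reordering the blocks, we have a $q\times q$ $\nu$-matrix $A'$.
By interlacing, the deletion of one row or column lowers the number of singular values above a given threshold by at most one.
The empirical distributions change by $O(\alpha)$.
So $A'$ is $\beta$-flat with $\beta=O(\alpha)$.

Let $r=\lceil(1-\beta)q\rceil$.
The Gram determinants of all sets of $r$ rows of $A'$ add up to the $r$-th elementary symmetric function of the squared singular values.
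Therefore some $r$ rows have Gram determinant at least $(1-\beta)^{2r}q^r/\binom qr$.

We keep these rows and choose the other $q-r$ rows one at a time.
Since $\nu$ is isotropic, the expected squared distance of a $\nu$-random point from a linear subspace of codimension $i$ is $i$.
So some point in the support of $\nu$ has at least this squared distance.
Choosing such points for $i=q-r,\dots,1$, we obtain a $2\beta$-balanced $\nu$-matrix $A$ with
\[
(\det A)^2\ge\frac{(1-\beta)^{2r}q^r(q-r)!}{\binom qr}\ge e^{-O(\alpha\log(1/\alpha))q}\,q^q .
\]
The theorem follows by taking $\alpha$ small in terms of $\eps$.
\end{proof}

\section{Covering by Translates}\label{sec:translates}

In this section we cover products of small sets that stay away from the boundary.
The first lemma bounds the cost of auxiliary vertices.

\begin{lemm}\label{lem:cara}
Let $Q$ be a polytope of dimension $q$.
If a set of at most $q+1+k$ vertices of $Q$ has a $q$-dimensional convex hull, then this hull is a union of at most $\binom{q+1+k}{k}$ vertex simplices of $Q$.
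\end{lemm}

\begin{proof}
By Carath\'eodory's theorem, each point of the hull lies in the hull of an affinely independent subset.
This subset extends within the given set to an affinely independent one of size $q+1$.
\end{proof}

The second lemma shows that few auxiliary vertices suffice to approximate any point.
For the cube it is the binary expansion of a vector into $0/1$-vectors.
It resembles the expansion into characteristic vectors in~\cite[Section 3]{Kue20}.

\begin{lemm}\label{lem:expand}
Let $Q$ be a product of polytopes of dimension at most $d$, and let $k\ge0$.
Every $z\in Q$ has distance at most $(\frac d{d+1})^k\operatorname{diam}Q$ from a convex combination of $k+1$ vertices of $Q$.
\end{lemm}

\begin{proof}
In each factor, $z$ is a convex combination of at most $d+1$ vertices, one of which has weight at least $1/(d+1)$.
So $z=\frac1{d+1}v+\frac d{d+1}z_1$ with a vertex $v$ of $Q$ and a point $z_1\in Q$.
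Carry out this step $k$ times and replace the last remainder $z_k$ by a vertex.
\end{proof}

\begin{defn}
Let $0<\delta\le1/2$.
A \emph{$\delta$-cell} is a triple $(R,\mu,X)$ with the following properties: $R$ is a polytope of positive dimension, $\mu$ is a probability measure on its vertices with mean $x$ and non-singular covariance, and $X$ is a compact set of positive volume in the relative interior of $(1-\delta)x+\delta R$.
Its \emph{weight} is $\vol X/\sqrt{\det\Cov(\mu)}$.
\end{defn}

We cover products of cells by random translates of one simplex, following Rogers~\cite{Rog57}.

\begin{prop}\label{prop:cells}
Fix a finite family of $\delta$-cells and $\eps>0$.
There is a constant $c$ with the following property.
Let $(R_j,\mu_j,X_j)$, $1\le j\le m$, be members of the family, with repetitions allowed and with weights $w_j$.
Put $Q=\prod_jR_j$ and $q=\dim Q$.
Then $X=\prod_jX_j$ is covered by at most
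\[
c\,e^{\eps q}\,w_1\cdots w_m\Big(\frac{\sqrt q}{e(1-\delta)}\Big)^q
\]
vertex simplices of $Q$.
\end{prop}

\begin{proof}
The constant $c$ takes care of bounded $q$, so let $q$ be large.
After affine changes of coordinates, all $\mu_j$ are isotropic.
Then $w_j=\vol X_j$, and $X_j$ lies in the interior of $\delta R_j$.
Implied constants depend only on the family.

Let $\alpha>0$ be small.
Choose $\eta>0$ such that, for every cell of the family, the closed $\eta$-neighborhood of $X_j$ in the maximum norm lies in $\delta R_j$ and has volume at most $e^\alpha w_j$.
Then $X^+:=X+[-\eta,\eta]^q$ satisfies
\[
X^+\subseteq\delta Q,\qquad\vol X^+\le e^{\alpha q}w_1\cdots w_m .
\]
Apply Theorem~\ref{thm:det} to $\prod_j\mu_j$ with a parameter $\alpha'$ that is small in terms of $\alpha$ and $\eta$.
Let $v_1,\dots,v_q$ be the rows of the resulting matrix $A$, which are vertices of $Q$.
Let $\sigma$ be the simplex spanned by them and $v_0:=0$, and let $o$ be its centroid.
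We claim that
\begin{enumerate}
\item[$(S1)$] $\vol\sigma\ge e^{-\alpha q}q^{q/2}/q!$,
\item[$(S2)$] the box $[-\eta,\eta]^q$ contains $o$ and at least half of the volume of $\sigma$,
\item[$(S3)$] $\sigma$ contains the ball of radius $\rho:=e^{-\alpha q}$ around $o$.
\end{enumerate}

Property $(S1)$ is the determinant bound.
As $A$ is $\alpha'$-balanced, every column has mean $O(\alpha')$ and mean square $1+O(\alpha')$.
In particular, $o\in[-\eta/2,\eta/2]^q$.
If $E_0,\dots,E_q$ are independent exponential variables of mean $1$, then
\[
o+\frac{\sum_i(E_i-1)(v_i-o)}{\sum_iE_i}
\]
is uniformly distributed in $\sigma$.
Each coordinate of the numerator has fourth moment $O(q^2)$, so its absolute value exceeds $\eta q/4$ with probability $O(\eta^{-4}q^{-2})$.
The denominator is at least $q/2$ with probability $1-O(1/q)$.
A union bound proves $(S2)$.

The squared singular values of $A$ have sum $(1+O(\alpha'))q^2$.
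By the inequality of arithmetic and geometric means, the largest $q-1$ of them have product at most $e^{1+O(\alpha')q}q^{q-1}$.
The determinant bound then shows that the least singular value is at least $e^{-O(\alpha')q}$.
Now $\sigma$ is the image under $A^\top$ of the standard simplex, which contains a ball of radius $1/((q+1)\sqrt q)$ around its centroid.
This proves $(S3)$.

Write $B_r$ for the ball of radius $r$ around $0$, and set
\[
r:=\frac{\rho}{4q},\qquad S:=(1-\delta)\Big(\frac oq+\Big(1-\frac1q\Big)\big(\sigma\cap[-\eta,\eta]^q\big)\Big).
\]
By $(S2)$ and $(S3)$,
\[
S\subseteq[-\eta,\eta]^q,\qquad\vol S\ge\tfrac18(1-\delta)^q\vol\sigma,\qquad S+B_{2r}\subseteq(1-\delta)\sigma .
\]
Take an $r$-net in $X$ with $e^{O(q^2)}$ points.
Every net point $y$ satisfies $y-S\subseteq X^+$.
So if $u$ is uniform in $X^+$, then $y\in u+S$ with probability $\vol S/\vol X^+$.
Among
\[
T:=\lceil q^3\vol X^+/\vol S\rceil
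\]
independent translates $u+S$, none contains $y$ with probability at most $e^{-q^3}$.
Hence some $T$ translates cover the net.

Each of the translation vectors has the form $u=\delta z$ with $z\in Q$.
By Lemma~\ref{lem:expand}, there is a convex combination $z'$ of $O(\alpha q)$ vertices of $Q$ with $|z-z'|\le r$.
Thus $X$ is covered by the $T$ sets
\[
\delta z'+S+B_{2r}\subseteq\delta z'+(1-\delta)\sigma .
\]
The point $v_0=0$ is a convex combination of $O(1)$ vertices of $Q$.
Indeed, it is the mean of the random vertex obtained by sampling once for each cell of the family and using this sample in all factors equal to that cell.

Therefore $\delta z'+(1-\delta)\sigma$ lies in the convex hull of $q+O(\alpha q)$ vertices of $Q$, and this hull has dimension $q$.
By Lemma~\ref{lem:cara} it is covered by $e^{O(\alpha\log(1/\alpha))q}$ vertex simplices.
Using $(S1)$ to bound $T$, we have covered $X$ by at most
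\[
e^{O(\alpha\log(1/\alpha))q}\,w_1\cdots w_m\,\frac{q!}{(1-\delta)^qq^{q/2}}
\]
vertex simplices.
For small $\alpha$, Stirling's formula gives the stated bound.
\end{proof}

From now on we also regard a single point as a cell of dimension $0$ and weight $1$, and we put $\kappa=1$ for a point.
Such factors do not affect Proposition~\ref{prop:cells}, where we take $c\ge1$ and $0^0=1$.

\section{The Covering Number $C(P^m)$}\label{sec:upper}

Finitely many cells cannot cover a neighborhood of the boundary of $P$.
We therefore split off all small barycentric coordinates and collect them in cubes of much lower dimension.
This leads to a recursive estimate.

\begin{prop}\label{prop:recursion}
For every polytope $P$ of dimension $d\ge1$ there is a constant $B$ with the following property.
Fix $\eps>0$ and an integer $t\ge d$, and let $m$ be sufficiently large in terms of $P$, $\eps$ and $t$.
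Put $n=dm$ and $s=\sqrt n/e$.
If $b>0$ satisfies $C(I^k)\le b^k$ for all $1\le k\le\lceil n/t\rceil$, then
\[
C(P^m)\le e^{\eps n}\Big((\kappa(P)+\eps)s^d+B\sum_{i=1}^db^is^{d-i}\Big)^m .
\]
\end{prop}

\begin{proof}
Fix a triangulation of $P$ by vertex simplices.
A \emph{flag} is a triple $(S,G,v)$, where $S$ is a $d$-simplex of the triangulation, $G$ is a face of $S$, possibly $S$ itself, and $v$ is a vertex of $G$.
Its \emph{codimension} is $d-\dim G$.
Let $B$ be the sum of $\kappa(G)+1$ over all flags of positive codimension.
Choose $0<\delta\le1/2$ with $(1-\delta)^{-1}\le e^{\eps/3}$.

\begin{description}
\item[Step 1: Splitting a point of $P$]
Let $0<\beta\le1/((d+1)(t+1))$.
Let $X(G,v)$ be the set of points of $G$ whose barycentric coordinates satisfy
\[
\lambda_u\ge\beta\quad\text{and}\quad\lambda_v\ge\lambda_u-2t\beta\qquad\text{for all vertices $u$ of $G$}.
\]
We claim that every $y\in P$ has a flag $(S,G,v)$ for which
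\begin{equation}\label{eq:split}
y=(1-t\beta)y'+t\beta v+\beta\sum_{u}a_u(u-v),\qquad y'\in X(G,v),\quad0\le a_u\le1,
\end{equation}
where $u$ runs over the vertices of $S$ outside $G$.

Choose $S$ containing $y$, and let $\lambda_u$ be the coordinates of $y$ in $S$.
Let $v$ have the largest coordinate, so that $\lambda_v\ge(t+1)\beta$.
Let $G$ be spanned by the vertices with $\lambda_u\ge\beta$, and put $a_u=\lambda_u/\beta$ for the others.
Then \eqref{eq:split} determines $y'$.
Its coordinates, multiplied by $1-t\beta$, are $\lambda_u$ at the vertices $u\ne v$ of $G$ and at least $\lambda_v-t\beta$ at $v$.
Since $t\beta\le1/2$, this gives $y'\in X(G,v)$.

\item[Step 2: Choosing the cells]
Every point of $P$ lies in at most $d+1$ of the sets $X(S,v)$ with $\dim S=d$.
Almost every point lies in exactly one of them once $\beta$ is small enough.
By dominated convergence we can fix $\beta$ such that
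\[
\sum_{S,v}\int_{X(S,v)}D_P^{-1/2}<\kappa(P)+\eps .
\]
For a flag $(S,G,v)$ put $R=P$ if $G=S$, and $R=G$ otherwise.
If $R$ is a point, we use it as a cell.
If not, $X(G,v)$ is a compact subset of the relative interior of $R$.
Cover it by those closed cubes of a fine grid in the affine hull of $R$ that meet it.
In each cube $X$ choose a point $x\in X(G,v)$, and let $\mu$ attain $D_R(x)$.
For a fine enough grid, each $(R,\mu,X)$ is a $\delta$-cell.
By Lemma~\ref{lem:basic}~(ii), the total weight of these cells tends to $\int_{X(G,v)}D_R^{-1/2}$ as the mesh tends to zero.

A \emph{type} is a flag together with one of its cells.
We fix the grids such that the types of codimension $0$ have total weight at most $\kappa(P)+\eps$, and the other types have total weight at most $B$.

\item[Step 3: Covering the points with given types]
Fix a sequence of $m$ types with flags $(S_j,G_j,v_j)$, cells $(R_j,\mu_j,X_j)$ and weights $w_j$.
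Let $k$ be the sum of their codimensions, so that $q:=\dim\prod_jR_j=n-k$.
Consider the $k$ vectors $u-v_j$, where $u$ is a vertex of $S_j$ outside $G_j$ and the vector is placed in the $j$-th factor of $(\R^d)^m$.
List them in the order of $j$ and distribute them cyclically into $t$ groups.
Each group has at most $\lceil n/t\rceil$ members.
As $t\ge d$, no group contains two vectors from the same factor.

Let $\Pi_l$ be the parallelepiped spanned by the $l$-th group at the vertex $(v_1,\dots,v_m)$.
It is an affine cube whose vertices are vertices of $P^m$.
By \eqref{eq:split}, the polytope $P^m$ is covered by the sets
\begin{equation}\label{eq:join}
(1-t\beta)(X_1\times\dots\times X_m)+\beta\Pi_1+\dots+\beta\Pi_t ,
\end{equation}
taken over all sequences of types.

Cover $\prod_jX_j$ by Proposition~\ref{prop:cells}, with $\eps/3$ in place of $\eps$.
Cover each $\Pi_l$ by at most $b^{\dim\Pi_l}$ of its vertex simplices.
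A choice of one simplex from each of these $t+1$ covers involves at most $n+1+t$ vertices of $P^m$.
Their convex hull has dimension $n$, because the directions of $\prod_jR_j$ and the $k$ listed vectors span $\R^n$.
These hulls cover \eqref{eq:join}.
By Lemma~\ref{lem:cara}, the set \eqref{eq:join} is covered by at most
\[
\binom{n+1+t}{t}\,c\,e^{2\eps n/3}\,w_1\cdots w_m\,s^{n-k}b^k\le e^{\eps n}\,w_1\cdots w_m\,s^{n-k}b^k
\]
vertex simplices of $P^m$.
The last inequality holds for large $m$, independently of $b$ and of the types.
A type of codimension $i$ and weight $w$ contributes the factor $ws^{d-i}b^i$.
Summing over all sequences of types proves the proposition.\qedhere
\end{description}
\end{proof}

We apply this estimate twice, first for a rough bound on cubes and then for the exact constant.

\begin{proof}[Proof of the upper bound in Theorem~\ref{thm:powers}]
We first show that there is a constant $b_0$ with
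\begin{equation}\label{eq:rough}
C(I^n)\le(b_0\sqrt n)^n\qquad\text{for all }n\ge1 .
\end{equation}
Let $B$ be the constant of Proposition~\ref{prop:recursion} for the segment, and fix $t\ge2$ with $eB\sqrt{2/t}\le1/2$.
Choose $n_0\ge t$ such that the proposition holds with $\eps=1$ for all $n\ge n_0$, and put $b_0=\max(\sqrt{n_0},2\pi+2)$.
For $n<n_0$, the bound \eqref{eq:rough} follows from $C(I^n)\le n!$.
For $n\ge n_0$ we have $\lceil n/t\rceil<n$ and $\lceil n/t\rceil\le2n/t$.
By induction we may take $b=b_0\sqrt{2n/t}$, which gives
\[
C(I^n)\le\Big((\pi+1)\sqrt n+eBb_0\sqrt{2n/t}\Big)^n\le(b_0\sqrt n)^n .
\]

Now let $P$ be arbitrary, with its own constant $B$, and fix $\eps>0$ and $t\ge d$.
By \eqref{eq:rough}, for large $m$ we can apply Proposition~\ref{prop:recursion} with $b=b_0\sqrt{2n/t}=eb_0\sqrt{2/t}\cdot s$.
This yields
\[
\limsup_{m\to\infty}\Big(\frac{C(P^m)}{(\sqrt n/e)^n}\Big)^{1/m}\le e^{\eps d}\Big(\kappa(P)+\eps+B\sum_{i=1}^d\big(eb_0\sqrt{2/t}\big)^i\Big).
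\]
Neither $B$ nor $b_0$ depends on the present $t$ and $\eps$.
So the right-hand side tends to $\kappa(P)$ as $t\to\infty$ and $\eps\to0$.
Together with Section~\ref{sec:lower} and $C^*\le C$, this proves Theorem~\ref{thm:powers}, and with it Theorem~\ref{thm:cube}.
\end{proof}

\begin{thebibliography}{McD89}

\bibitem[BS05]{BS05}
A.~Bliss and F.~E. Su, \emph{Lower bounds for simplicial covers and triangulations of cubes}, Discrete Comput. Geom. \textbf{33} (2005), 669--686.

\bibitem[CD16]{CD16}
S.~Chatterjee and A.~Dembo, \emph{Nonlinear large deviations}, Adv. Math. \textbf{299} (2016), 396--450.

\bibitem[DJ97]{DJ97}
J.~A. Davis and J.~Jedwab, \emph{A unifying construction for difference sets}, J. Combin. Theory Ser. A \textbf{80} (1997), 13--78.

\bibitem[FR85]{FR85}
P.~Frankl and V.~R\"odl, \emph{Near perfect coverings in graphs and hypergraphs}, European J. Combin. \textbf{6} (1985), 317--326.

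\bibitem[Gla12]{Gla12}
A.~Glazyrin, \emph{Lower bounds for the simplexity of the $n$-cube}, Discrete Math. \textbf{312} (2012), 3656--3662.

\bibitem[Hai91]{Hai91}
M.~Haiman, \emph{A simple and relatively efficient triangulation of the $n$-cube}, Discrete Comput. Geom. \textbf{6} (1991), 287--289.

\bibitem[HA96]{HA96}
R.~B. Hughes and M.~R. Anderson, \emph{Simplexity of the cube}, Discrete Math. \textbf{158} (1996), 99--150.

\bibitem[K\"uh20]{Kue20}
L.~K\"uhne, \emph{The universality of the resonance arrangement and its Betti numbers}, arXiv:2008.10553 (2020).

\bibitem[McD89]{McD89}
C.~McDiarmid, \emph{On the method of bounded differences}, Surveys in Combinatorics, Cambridge Univ. Press, 1989, 148--188.

\bibitem[McF73]{McF73}
R.~L. McFarland, \emph{A family of difference sets in non-cyclic groups}, J. Combin. Theory Ser. A \textbf{15} (1973), 1--10.

\bibitem[OS03]{OS03}
D.~Orden and F.~Santos, \emph{Asymptotically efficient triangulations of the $d$-cube}, Discrete Comput. Geom. \textbf{30} (2003), 509--528.

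\bibitem[PS89]{PS89}
N.~Pippenger and J.~Spencer, \emph{Asymptotic behavior of the chromatic index for hypergraphs}, J. Combin. Theory Ser. A \textbf{51} (1989), 24--42.

\bibitem[Pis81]{Pis81}
G.~Pisier, \emph{Remarques sur un r\'esultat non publi\'e de B.~Maurey}, S\'eminaire d'Analyse Fonctionnelle 1980--1981, Exp. No.~5, \'Ecole Polytechnique, 1981.

\bibitem[Rog57]{Rog57}
C.~A. Rogers, \emph{A note on coverings}, Mathematika \textbf{4} (1957), 1--6.

\bibitem[Rys56]{Rys56}
H.~J. Ryser, \emph{Maximal determinants in combinatorial investigations}, Canad. J. Math. \textbf{8} (1956), 245--249.

\bibitem[SS18]{SS18}
T.~Seacrest and F.~E. Su, \emph{A lower bound technique for triangulations of simplotopes}, SIAM J. Discrete Math. \textbf{32} (2018), 1--28.

\bibitem[Smi00]{Smi00}
W.~D. Smith, \emph{A lower bound for the simplexity of the $n$-cube via hyperbolic volumes}, European J. Combin. \textbf{21} (2000), 131--137.

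\bibitem[Tod76]{Tod76}
M.~J. Todd, \emph{The computation of fixed points and applications}, Lecture Notes in Economics and Mathematical Systems 124, Springer, 1976.

\bibitem[Vil09]{Vil09}
C.~Villani, \emph{Optimal transport: old and new}, Springer, 2009.

\end{thebibliography}

\end{document}
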